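\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\bJ}{\mathbf J}
\newcommand{\m}{\mathsf m}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{SRB Measures of Self-Consistent Transfer Operators and the Thermodynamic Limit of Coupled Expanding Maps}
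\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ globally coupled smooth expanding circle maps, under an explicit condition that keeps the coupled map expanding. Each finite system has a unique SRB measure, but the self-consistent transfer operator that governs the limit $N\to\infty$ can be chaotic. We prove that if the recurrent dynamics of this operator is hyperbolic, then every limit of the stationary statistics of the empirical measure is a convex combination of the SRB measures of its attractors. No noise is added: these measures are selected by the deterministic finite-size fluctuations. When there is one attractor, the thermodynamic limit exists and satisfies a linear response formula. We show that this situation occurs robustly, with any number of macroscopic unstable directions. Finally, we show that macroscopic hyperbolicity cannot be dropped. There is a system whose response to the coupling strength is smooth for every $N$, and whose thermodynamic limit is discontinuous on a set of positive Lebesgue measure.
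\end{abstract}

\section{Introduction}

A central problem about interacting chaotic systems is to describe their long-time statistics when the number $N$ of units is large. For globally coupled maps the limit $N\to\infty$ over a fixed time interval is well understood: the distribution of the units evolves under a nonlinear map, the self-consistent transfer operator. A long experiment takes the limits in the other order. It samples the SRB measure $\mu_N$ of the finite system. One would like to know what $\mu_N$ converges to, and how the limit responds to a change of parameters.

The known answers concern equilibria. For weakly coupled expanding maps, J\"arvenp\"a\"a \cite{Ja} proved convergence of $\mu_N$, Keller \cite{Ke} proved that the self-consistent operator has a globally attracting fixed density, and S\'elley and Tanzi \cite{ST} proved linear response for this density (see also \cite{Ga}). Ekstroem, Tanzi and Tenaglia \cite{ETT} obtained quantitative propagation of chaos, uniformly in time, at weak coupling; for Gaussian fluctuations see \cite{Ch,ETT}. At stronger coupling, several stable fixed densities can coexist although $\mu_N$ is unique \cite{BKZ,BL}, and their stability can be read from the differential of the operator \cite{CGT}. Ahmad and Tanzi \cite{AT} showed that this differential also determines the Lyapunov exponents of macroscopic observables.

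Numerical work going back to Kaneko \cite{Ka} shows, however, that the mean field often does not settle to an equilibrium, and that its motion can be chaotic (see \cite{CFVV} and the review \cite{Ta}). The self-consistent operator then has uncountably many invariant measures on a single attractor, and propagation of chaos does not say which one is observed. The chaotic hypothesis of Gallavotti and Cohen \cite{GC} suggests treating the macroscopic dynamics as hyperbolic and using its SRB measure. Wormell and Gottwald \cite{WG} argued that a finite population behaves like a small random perturbation of the limit. They found numerically that linear response can fail in the limit even for uniformly expanding units, and Wormell \cite{Wo} found numerically a macroscopic homoclinic tangency.

In this paper we prove the corresponding theorems for the model of \cite{ST},
\begin{equation}\label{Eq:Finite}
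\bF(x)_i=f\Big(x_i+\frac tN\sum_{j=1}^Nh(x_i,x_j)\Big),\qquad x\in\T^N .
\end{equation}
We show that on a hyperbolic macroscopic attractor \emph{the thermodynamic limit of the SRB measures is the SRB measure of the thermodynamic limit}. We deduce linear response in the chaotic phase, and we show that it can fail without macroscopic hyperbolicity. We know of no earlier result that identifies the limit of $\mu_N$ when the self-consistent operator is chaotic.

The closest classical statement is the stochastic stability of hyperbolic attractors \cite{Ki}, and as in \cite{Ki,CY} we recognise the SRB measure by its entropy. In those works the noise is prescribed and Markov. Here it is a deterministic function of the orbit, and nothing is assumed about its law. Our main new tool is an analogue of the Bowen--Ruelle volume lemma \cite{Bo} in which the volume is $\mu_N$ and the Jacobian is that of the self-consistent operator.

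We do not determine the weights of coexisting attractors or a rate of convergence. We also leave open whether the derivatives $\partial_t\mu_N$ converge, and what is selected on a non-uniformly hyperbolic attractor.

\subsection{Setup}
\paragraph{Function spaces and norms} Let $\T=\R/\Z$ and let $\mc M$ be the set of probability measures on $\T$. We identify densities with measures, so $1$ is Lebesgue measure. For a distribution $u$ put
\[
\|u\|_{\mc H}^2=\sum_{k\in\Z}(1+k^2)^{-3}|\hat u(k)|^2,\qquad |u|_r=\sup\{\langle u,\varphi\rangle:\|\varphi\|_{C^r}\le1\}.
\]
Then $|u|_4\le|u|_3\le C\|u\|_{\mc H}$. Let $\mc H$ be the affine Hilbert space of real distributions with $\hat u(0)=1$ and $\|u\|_{\mc H}<\infty$. It induces the weak topology on its compact subset $\mc M$. Constants $C$ may change from line to line. They never depend on $N$ or on time.

\paragraph{Coupled dynamics} Let $f\in C^\infty(\T,\T)$ with $\omega=\min|f'|>1$, and $h\in C^\infty(\T^2,\R)$. Our standing assumption is
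\begin{equation}\label{Eq:E}
\lambda:=\omega\big(1+\min(t\partial_1h)-\max|t\partial_2h|\big)>1.\tag{E}
\end{equation}
It makes $\bF$ an expanding map for every $N$ (Lemma \ref{Lem:App}). So $\bF$ has a unique absolutely continuous invariant probability $\mu_N=\mu_{N,t}$. Its density $p_N$ is smooth and positive, and depends smoothly on $t$. For $w\in\mc H$ let
\[
A_w(x)=t\langle w,h(x,\cdot)\rangle,\qquad F_w(x)=f(x+A_w(x)),
\]
and let $P_w$ be the push-forward by $F_w$. The self-consistent transfer operator is $\mc L\mu=P_\mu\mu$, $\mu\in\mc M$. The empirical measure $\m(x)=\frac1N\sum_i\delta_{x_i}$ satisfies $\m\circ\bF=\mc L\circ\m$.

\paragraph{Macroscopic dynamics} The operator $\mc L$ is not invertible, and differentiating it costs a derivative of the density. Both problems disappear if one records the history of the system. Let $\mc K$ be the compact set of sequences $z=(z_0,z_1,\dots)$ in $\mc M$, where $z_k$ is the state $k$ steps ago. Define
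\begin{equation}\label{Eq:T}
R(z)=\lim_{k\to\infty}P_{z_0}P_{z_1}\cdots P_{z_k}1,\qquad Tz=(R(z),z_0,z_1,\dots).
\end{equation}
Since $R(z)=P_{z_0}R(z_1,z_2,\dots)$, on the set $\mc A=\bigcap_nT^n\mc K$ we have $z_k=\mc Lz_{k+1}$ and $R(z)=\mc Lz_0$. Conversely, by Lemma \ref{Lem:Memory}, every backward orbit of $\mc L$ that is bounded in $C^1$ belongs to $\mc A$. Thus \emph{$T|_{\mc A}$ is the natural extension of $\mc L$ on its global attractor}. For $\beta\in(0,1)$ let $X\supset\mc K$ be the affine Hilbert space of sequences in $\mc H$ with
\[
\|z\|^2=\sum_{k\ge0}\beta^{2k}\|z_k\|_{\mc H}^2<\infty .
\]
We fix $\beta$ close to $1$, so that $T$ extends to a $C^5$ map of $X$ (Proposition \ref{Prop:Smooth}).

\paragraph{Hyperbolicity} A compact set $\Lambda=T\Lambda\subset\mc K$ is \emph{hyperbolic} if it has a continuous splitting $E^u\oplus E^s$ with $\dim E^u<\infty$, $DT\,E^u=E^u$ and $DT\,E^s\subset E^s$, such that $\|DT^n|_{E^s}\|$ and $\|(DT^n|_{E^u})^{-1}\|$ decay exponentially, uniformly on $\Lambda$. We write $J_n(z)$ for the volume Jacobian of $DT^n$ on $E^u(z)$.

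A \emph{$\delta$-pseudo-orbit} is a sequence with $\|y(k+1)-Ty(k)\|\le\delta$. The \emph{chain recurrent set} $\mc R$ consists of the points that lie on a periodic $\delta$-pseudo-orbit in $\mc K$ for every $\delta>0$. It carries all invariant measures. A \emph{basic set} is a transitive, locally maximal hyperbolic set that is open in $\mc R$. It is an \emph{attractor} if it contains the unstable manifolds of its points, or equivalently if it is the maximal invariant set of a trapping neighbourhood. An invariant probability $\nu$ on $\Lambda$ is an \emph{SRB measure} if its entropy satisfies
\begin{equation}\label{Eq:Pesin}
\ent(\nu)=\int\log J_1\,d\nu .
\end{equation}
When $\dim E^u\ge1$ this is equivalent to having absolutely continuous conditional measures on unstable manifolds \cite{BY}.

\paragraph{Statistics of the finite system} Let $(x(n))_{n\in\Z}$ be the stationary two-sided orbit of $\bF$ with $x(0)$ distributed according to $\mu_N$. We write $\PP$ and $\E$ for its law and expectation. Put
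\[
Z(n)=\big(\m(x(n)),\m(x(n-1)),\dots\big)\in\mc K,
\]
and let $\nu_N=\nu_{N,t}$ be the law of $Z(0)$. By the ergodic theorem, $\nu_N$ gives the time averages and time correlations of all continuous functions of the empirical measure, for Lebesgue almost every initial condition.

\subsection{Summary of the results and outline of the paper}
Our main theorem identifies the limits of $\nu_N$.

\begin{theorem}\label{Thm:Main}
Assume \eqref{Eq:E}, and let $\nu$ be a weak limit point of $\nu_N$ as $N\to\infty$. Then $\nu$ is $T$-invariant. If $\Lambda$ is a basic set with $\nu(\Lambda)>0$, then $\Lambda$ is an attractor and $\nu(\cdot\,|\Lambda)$ is its unique SRB measure.

In particular, if $\mc R$ is hyperbolic, then $\nu$ is a convex combination of the SRB measures of finitely many attractors.
\end{theorem}

The second theorem extends linear response from stable equilibria to chaotic macroscopic states.

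\begin{theorem}\label{Thm:Response}
Suppose that at $t=\hat t$ condition \eqref{Eq:E} holds, and that $\mc R$ is hyperbolic and contains exactly one attractor. Then the same is true for $t$ near $\hat t$, and on this interval of parameters:
\begin{itemize}
\item[(i)] $\nu_{N,t}$ converges to the SRB measure $\nu_t$ of the attractor, and for every $k$ the $k$-particle marginal density of $\mu_{N,t}$ converges uniformly to $\int z_0^{\otimes k}\,d\nu_t(z)$;
\item[(ii)] the limiting one-particle density $\rho(t)=\int z_0\,d\nu_t(z)$ is a $C^1$ function of $t$ with values in $C^r(\T)$, for every $r$;
\item[(iii)] for every $\Psi\in C^3(X)$ with bounded derivatives, $t\mapsto\int\Psi\,d\nu_t$ is $C^1$, and its derivative at $\hat t$ is given by \eqref{Eq:LR}.
\end{itemize}
\end{theorem}

\begin{remark}
For small $t$ the map $T$ is a contraction, $\mc R$ is one point, and $\rho(t)$ is the fixed density studied in \cite{ST}. If the attractor is not a point, then by (i) the stationary variance of some mean field $\frac1N\sum_i\varphi(x_i)$ has a positive limit. This is Kaneko's ``violation of the law of large numbers'', and the limit is the variance under $\nu_t$.
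\end{remark}

The third theorem shows that microscopic expansion allows a wide range of hyperbolic macroscopic dynamics, and that on its own it does not imply linear response.

\begin{theorem}\label{Thm:Examples}\leavevmode
\begin{itemize}
\item[(i)] Let $G$ be a smooth embedding of a compact convex body of $\R^D$ into its interior, with hyperbolic chain recurrent set. There is a non-empty $C^\infty$-open set of pairs $(f,h)$ such that, at $t=1$, \eqref{Eq:E} holds, $\mc R$ is hyperbolic, and $T|_{\mc R}$ is topologically conjugate to $G$ on its chain recurrent set. The conjugacy preserves attractors and unstable dimensions.
\item[(ii)] There are smooth $f,h,\varphi$ such that \eqref{Eq:E} holds for all $t\in[0,4]$, with the following property. Any function on $[0,4]$ whose value at each $t$ is a limit point of $\int\varphi(x_1)\,d\mu_{N,t}$ is discontinuous on a set of positive Lebesgue measure.
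\end{itemize}
\end{theorem}

\begin{remark}
Take for $G$ the product of $d$ copies of Plykin's map of the disc, whose chain recurrent set consists of a mixing hyperbolic attractor and finitely many repelling periodic points. Then Theorem \ref{Thm:Response} applies on an open set of systems with exactly $d$ positive macroscopic Lyapunov exponents. The idea that thermodynamic limits can approximate arbitrary maps has been put forward in lectures by Wormell, and a description of the limit through its past mean fields appears in \cite{WG}.
\end{remark}

The proof of Theorem \ref{Thm:Main} rests on four propositions. In Section \ref{Sec:Macro} we prove the first and recall the hyperbolic theory that it makes available.

\begin{proposition}\label{Prop:Smooth}
If $\beta$ is close enough to $1$, then $R$ extends to a map from $X$ to the smooth probability densities which is $C^5$ into every $C^r(\T)$, with bounded derivatives. This holds jointly in $(z,t)$, locally in $t$. The densities $R(z)$ are uniformly bounded below.
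\end{proposition}

In Section \ref{Sec:Noise} we bound the fluctuation $\zeta(n)=\|Z(n+1)-TZ(n)\|$. No stability or hyperbolicity of $T$ is needed for this.

\begin{proposition}\label{Prop:Noise}
For every $\epsilon>0$ we have $\E\,\zeta(0)^2\le C_\epsilon N^{-1+\epsilon}$.
\end{proposition}

Section \ref{Sec:Volume} contains the volume lemma. It says that the fluctuations really do spread in all macroscopic unstable directions.

\begin{proposition}\label{Prop:Volume}
There is $B>1$ with the following property. Let $\Lambda$ be hyperbolic with $\dim E^u=d\ge1$, let $\epsilon\in(0,1/8)$ and $q\ge1$, and put $L=\lfloor\log N/(4\log B)\rfloor$. Then for all large $N$ and all $z\in\Lambda$,
\[
\mu_N\Big\{x:\ \|\m(\bF^{jL}x)-\mc L^{jL}z_0\|_{\mc H}\le N^{-\frac12+\epsilon}\text{ for }0\le j\le q\Big\}\le\frac{C_q\,N^{2\epsilon dq}}{J_{qL}(z)} .
\]
\end{proposition}

Near a hyperbolic set, macroscopic observations determine the orbit up to the size of the fluctuations. The entropy produced at scale $N^{-1/2}$ is therefore visible at scale one, and it survives the limit. We make this precise in Section \ref{Sec:Entropy}, where we also finish the proof of Theorem \ref{Thm:Main}.

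\begin{proposition}\label{Prop:Entropy}
For $\nu$ and $\Lambda$ as in Theorem \ref{Thm:Main}, the measure $\nu_\Lambda=\nu(\cdot\,|\Lambda)$ satisfies $\ent(\nu_\Lambda)\ge\int\log J_1\,d\nu_\Lambda$.
\end{proposition}

Theorems \ref{Thm:Response} and \ref{Thm:Examples} are proved in Sections \ref{Sec:Response} and \ref{Sec:Examples}. Appendix \ref{App} contains the bounds on the derivatives of $\bF$.

\section{The Macroscopic Dynamics}\label{Sec:Macro}
For $w\in\mc M$ we have $|F_w'|\ge\lambda$. Fix a bounded convex neighbourhood $\mc U$ of $\mc M$ in $\mc H$ on which $|F_w'|\ge\lambda'>1$. The maps $F_w$, $w\in\mc U$, are bounded in every $C^r$.

\begin{lemma}\label{Lem:Memory}
There is $\kappa<1$, depending only on $\lambda'$ and on a bound for $|F_w''|/(F_w')^2$, such that every product $P^{(n)}=P_{w_1}\cdots P_{w_n}$ with $w_i\in\mc U$ satisfies, for $r\ge1$,
\[
P^{(n)}1\ge1/C,\qquad\|P^{(n)}\varphi\|_{C^r}\le C_r\|\varphi\|_{C^r},\qquad
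\|P^{(n)}\varphi\|_{C^r}\le C_r\kappa^n\|\varphi\|_{C^r}\ \text{ if }\textstyle\int\varphi=0.
\]
\end{lemma}
\begin{proof}
All $P_w$ map one cone of log-Lipschitz functions into one subcone of finite Hilbert diameter. This gives the lower bound, and exponential decay in $C^0$ for $C^1$ functions of zero mean \cite{Li}. Differentiating along inverse branches gives the Lasota--Yorke inequality
\[
\|P^{(n)}\varphi\|_{C^r}\le C_r(\lambda')^{-n}\|\varphi\|_{C^r}+C_r\|\varphi\|_{C^{r-1}}.
\]
Take $\kappa$ larger than $1/\lambda'$ and than the $C^0$ decay rate. Apply the inequality to blocks of a length $n_r$ with $C_r(\lambda')^{-n_r}\le\kappa^{n_r}/2$. The claims follow by induction on $r$.
\end{proof}

We will also use the formula
\begin{equation}\label{Eq:dP}
\partial_wP_w[u]\varphi=-\big(P_w(\varphi\,\partial_wF_w[u])\big)' .
\end{equation}
It shows that for $j\ge1$ the $j$-th derivative of $P_w$ maps $C^{r+j}$ boundedly into the functions of zero mean in $C^r$. The same holds for derivatives in $t$.

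\begin{proof}[Proof of Proposition \ref{Prop:Smooth}]
Covering $\mc M$ by finitely many small balls, we find a smooth $\chi_0:\mc H\to[0,1]$ with bounded derivatives, supported in $\mc U$ and equal to $1$ near $\mc M$. Then $\chi(w)=1+\chi_0(w)(w-1)$ maps $\mc H$ into $\mc U$ and is the identity near $\mc M$. We extend $R$ by reading $P_{z_k}$ as $P_{\chi(z_k)}$ in \eqref{Eq:T}. Thus
\begin{equation}\label{Eq:Series}
R=\sum_{k\ge0}R_k,\qquad R_0(z)=P_{z_0}1,\qquad R_k(z)=P_{z_0}\cdots P_{z_{k-1}}(P_{z_k}1-1).
\end{equation}
Each $R_k$ is smooth into $C^r$. Its $j$-th derivative is a sum of $(k+1)^j$ terms. Each term has at most $j$ differentiated factors, separated by strings of undifferentiated factors that act on functions of zero mean. The first $k+1$ components of a unit vector of $X$ have norm at most $\beta^{-k}$. Hence Lemma \ref{Lem:Memory} gives
\[
\|D^jR_k\|_{C^r}\le C_{r,j}(k+1)^j(\kappa\beta^{-j})^k .
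\]
This is summable for $j\le5$ once $\beta^5>\kappa$.
\end{proof}

The same estimate shows that $R$, with its first two derivatives, depends continuously on $(f,h)$, uniformly on $X$.

Consider now any map $Tz=(R(z),z_0,\dots)$ where $R$ has the regularity just proved. Then $T$ and $DT$ are injective, $T^{-1}$ is Lipschitz on $TX$, and every two-sided orbit lies in $\mc K$. Moreover $DT$ is the sum of a compact operator and an operator of norm $\beta$. We use the following standard facts about such maps. For hyperbolic sets of maps of Banach spaces see \cite[\S15]{RuE}, \cite{SW} and \cite[\S7.6]{He}.

\begin{itemize}
\item[(H1)] \emph{Shadowing.} For a basic set $\Lambda$ there are $\delta,\delta'>0$ and $\theta<1$ as follows. Every finite $\delta'$-pseudo-orbit in the $\delta'$-neighbourhood of $\Lambda$ stays within $\delta/2$ of an orbit in $\Lambda$. If an $\eta$-pseudo-orbit $y(0),\dots,y(n)$ stays within $\delta$ of the orbit of $z\in\Lambda$, then
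\begin{equation}\label{Eq:Expansive}
\|y(k)-T^kz\|\le C\big(\eta+\theta^{\min(k,n-k)}\big).
\end{equation}
\item[(H2)] \emph{Equilibrium states.} On a basic set the splitting is H\"older, and $T$ is a transitive Smale space with dense periodic points. Every H\"older potential has a unique equilibrium state. It is the derivative of the pressure, which is analytic on $C^\alpha(\Lambda)$ \cite[Chapter 7]{RuT}.
\item[(H3)] \emph{Entropy.} Every invariant probability on a hyperbolic set satisfies $\ent(\nu)\le\int\log J_1\,d\nu$ \cite{Thi}. If equality holds and $\dim E^u\ge1$, then its conditional measures on local unstable manifolds have positive densities \cite[Theorem 2 and Corollary 3]{BY}.
\item[(H4)] \emph{Stability.} If $\mc R$ is hyperbolic, it is a finite disjoint union of basic sets. After a $C^2$-small change of $R$, the chain recurrent set is still hyperbolic, and the dynamics on it is conjugate to $T|_{\mc R}$ by a unique homeomorphism close to the identity. This conjugacy preserves attractors and unstable dimensions.
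\end{itemize}

Since \eqref{Eq:Expansive} is important below, we recall why it holds. The differences $w_k=y(k)-T^kz$ solve $w_{k+1}=DT\,w_k+r_k$ with $\|r_k\|\le\eta+C\delta\|w_k\|$. Summing stable components forwards and unstable components backwards gives $\|w_k\|\le C\theta_0^{\min(k,n-k)}+C\sum_j\theta_0^{|k-j|}\|r_j\|$ with $\theta_0<1$. For $\theta\in(\theta_0,1)$, the number $M=\max_k\|w_k\|/(\eta+\theta^{\min(k,n-k)})$ therefore satisfies $M\le C+C\delta M$, and it suffices to take $\delta$ small.

\section{Size of the Fluctuations}\label{Sec:Noise}
We compare the coupled system with independent particles driven by a prescribed field, and then sum over all fields. The first step concerns a single particle.

\begin{lemma}\label{Lem:SubG}
There is $K>0$ with the following property. Let $a_0,a_1,\ldots\in\mc M$, let $y(0)$ be uniform on $\T$, and let $y(k+1)=F_{a_k}(y(k))$. Let $\rho_k^a$ be the density of $y(k)$. For $\|\varphi\|_{C^1}\le1$ put $\varphi_k=\varphi-\int\varphi\rho_k^a$. Then for all real $\xi_1,\dots,\xi_n$,
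\[
\int\exp\Big(\sum_{k=1}^n\xi_k\varphi_k(y(k))\Big)dy(0)\le\exp\Big(K\sum_{k=1}^n\xi_k^2\Big).
\]
\end{lemma}
\begin{proof}
Let $S$ be the sum in the exponent, and put $\xi_k=0$ for $k>n$. The $\sigma$-algebras generated by the $y(k)$ decrease. The conditional expectation of $S$ given $y(k)$ is $S_k=\sum_{j\ge k}\xi_j\varphi_j(y(j))+g_k(y(k))$, where
\[
g_k=\frac1{\rho_k^a}\sum_{1\le j<k}\xi_jP_{a_{k-1}}\cdots P_{a_j}(\varphi_j\rho_j^a).
\]
By Lemma \ref{Lem:Memory}, $\|g_k\|_\infty\le C\sum_{j<k}\kappa^{k-j}|\xi_j|$. Hence $S_1=S$, $S_k\to0$ uniformly, and $\sum_k\|S_k-S_{k+1}\|_\infty^2\le C\sum_k\xi_k^2$. Apply the Azuma--Hoeffding inequality to this reverse martingale.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Noise}]
\textbf{Step 1: Discretising the field.} The Fourier coefficients of $A_\mu$ decay faster than any power, uniformly in $\mu\in\mc M$. To know $A_\mu$ within $1/N$ in $C^2$, it is thus enough to know $C_\epsilon N^{\epsilon/2}$ coefficients with polynomial precision. So there is a finite set $\mc N\subset\mc M$ with
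\[
\log\#\mc N\le C_\epsilon N^\epsilon,\qquad\min_{a\in\mc N}\|A_\mu-A_a\|_{C^2}\le1/N\quad\text{for all }\mu\in\mc M.
\]
Fix $n$ and write $x(k)=\bF^kx$ and $\m_k=\m(x(k))$. Partition $\T^N$ into measurable sets $E_a$, $a\in\mc N^n$, such that $\|A_{\m_k}-A_{a_k}\|_{C^2}\le1/N$ on $E_a$ for $0\le k<n$.

\textbf{Step 2: A change of variables.} Let $\bF_{a_k}$ be the product of $N$ copies of $F_{a_k}$. Using one lift of $f$, the maps $\bF$ and $\bF_{a_k}$ lift to diffeomorphisms of $\R^N$, and all of them multiply integer translations by $\deg f$. Therefore
\[
\Phi_a=\bF_{a_0}^{-1}\circ\dots\circ\bF_{a_{n-1}}^{-1}\circ\bF^n
\]
descends to a diffeomorphism of $\T^N$. For $x\in E_a$ let $y(0)=\Phi_ax$ and $y(k+1)=\bF_{a_k}y(k)$. In the lift $y(n)=x(n)$, and
\[
|y_i(k)-x_i(k)|\le\lambda^{-1}\big(|y_i(k+1)-x_i(k+1)|+C/N\big).
\]
Hence $|y_i(k)-x_i(k)|\le C/N$ for all $i$ and $k\le n$. Together with Lemma \ref{Lem:App}(b), this gives
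\begin{equation}\label{Eq:JacPhi}
\log|\det D\Phi_a(x)|=\sum_{k<n}\Big(\log|\det D\bF(x(k))|-\sum_i\log|F_{a_k}'(y_i(k))|\Big)\ge-Cn .
\end{equation}

Let $\|\varphi\|_{C^1}\le1$, $\rho_k=P_{\m_{k-1}}\cdots P_{\m_0}1$, and $\Delta_k(x)=\langle\m_k-\rho_k,\varphi\rangle$. We have
\[
\rho_k-\rho_k^a=\sum_{j<k}P_{\m_{k-1}}\cdots P_{\m_{j+1}}(P_{\m_j}-P_{a_j})\rho_j^a .
\]
On $E_a$ this is $O(1/N)$ in $C^1$, by \eqref{Eq:dP} and Lemma \ref{Lem:Memory}. It follows that
\begin{equation}\label{Eq:Delta}
\Delta_k(x)=\frac1N\sum_i\varphi_k(y_i(k))+O(1/N)\qquad\text{on }E_a .
\end{equation}

\textbf{Step 3: An exponential moment.} Let $c=1/(16K)$ and let $\gamma_1,\dots,\gamma_n$ be independent standard Gaussians. By \eqref{Eq:JacPhi}, \eqref{Eq:Delta}, the identity $e^{b^2/2}=\E_\gamma e^{b\gamma_1}$ and Lemma \ref{Lem:SubG},
\begin{align*}
\int_{E_a}e^{cN\sum_{k=1}^n\Delta_k^2}dx&\le e^{Cn}\int_{\T^N}\exp\Big(\frac{2c}N\sum_k\Big(\sum_i\varphi_k(y_i(k))\Big)^2\Big)dy(0)\\
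&=e^{Cn}\,\E_\gamma\Big[\int_\T\exp\Big(2\sqrt{c/N}\sum_k\gamma_k\varphi_k(y_1(k))\Big)dy_1(0)\Big]^N\\
&\le e^{Cn}\,\E_\gamma e^{\sum_k\gamma_k^2/4}=e^{Cn}2^{n/2}.
\end{align*}
Sum over $a$ and apply Jensen's inequality for $\mu_N$. This gives
\[
\frac{cN}n\sum_{k=1}^n\E\,\Delta_k(x(0))^2\le C+C_\epsilon N^\epsilon+\frac1n\log\max p_N .
\]
Now let $n\to\infty$ with $N$ fixed. By Lemma \ref{Lem:Memory}, $\|\rho_k-R(Z(k-1))\|_{C^1}\le C\kappa^k$, so stationarity yields
\[
\E\,\langle\m(x(1))-R(Z(0)),\varphi\rangle^2\le C_\epsilon N^{-1+\epsilon}.
\]
Finally $\zeta(0)=\|\m(x(1))-R(Z(0))\|_{\mc H}$. We conclude by summing over Fourier modes, since $\sum_k k^2(1+k^2)^{-3}<\infty$.
\end{proof}

Since $Z(0)$ and $Z(1)$ have the same law, Proposition \ref{Prop:Noise} implies that every limit point of $\nu_N$ is $T$-invariant. It also shows that excursions from $\mc R$ are rare.

\begin{lemma}\label{Lem:Excursion}
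For every open neighbourhood $O$ of $\mc R$ in $\mc K$ we have $\nu_N(\mc K\setminus O)\le C_O N^{-1/2}$.
\end{lemma}
\begin{proof}
A point outside $\mc R$ has a neighbourhood that no $\eta$-pseudo-orbit visits twice, for some $\eta>0$. By compactness there are $\eta>0$ and $M$ such that every $\eta$-pseudo-orbit in $\mc K$ has at most $M$ terms outside $O$. So the number of $k\le n$ with $Z(k)\notin O$ is at most $M(1+\#\{k<n:\zeta(k)>\eta\})$. Take expectations, divide by $n$ and let $n\to\infty$. We get $\nu_N(\mc K\setminus O)\le M\eta^{-2}\E\,\zeta(0)^2$.
\end{proof}

\section{A Volume Lemma for the Empirical Measure}\label{Sec:Volume}
We need a class of densities on $\T^N$ that is preserved both by the dynamics and by observing the empirical measure at resolution $N^{-1/2}$. Consider the cones
\[
\mc V(a,b)=\big\{p\in C^2(\T^N):\ p>0,\ \ |\partial_i\log p|\le a\text{ for all }i,\ \ D^2\log p\ge-bI\big\}.
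\]
They are closed under sums, because $D^2\log(p+\tilde p)$ is a convex combination of $D^2\log p$ and $D^2\log\tilde p$ plus a positive semidefinite matrix. Let $\bP$ be the transfer operator of $\bF$. For $\rho\in\mc M$ and $\sigma\ge N^{-1/2}$ define the weight
\[
\ell_{\rho,\sigma}(x)=\exp\big(-\sigma^{-2}\|\m(x)-\rho\|_{\mc H}^2\big).
\]

\begin{remark}
These cones are related to the quasi-product classes of \cite{ETT}. There the mixed derivatives of $\log p$ are required to be small, which gives concentration of measure. In our regime $\mu_N$ need not concentrate. We use instead a one-sided bound on the Hessian, with an arbitrary constant, to prove that the empirical measure cannot concentrate too much.
\end{remark}

\begin{lemma}\label{Lem:Cone}
There are $a,b$ independent of $N$ such that $\mc V=\mc V(a,b)$ contains $p_N$ and is invariant under $p\mapsto\bP p$ and under all the maps $p\mapsto\ell_{\rho,\sigma}\bP p$.
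\end{lemma}
\begin{proof}
Let $p\in\mc V(a,b)$ and $\psi=\log p-\log|\det D\bF|$. Locally $\bP p$ is the sum of $e^{\psi\circ\mathbf G}$ over the inverse branches $\mathbf G$ of $\bF$. By Lemma \ref{Lem:App}, $|D\psi[w]|\le(a+C)\|w\|_1$ and $D^2\psi\ge-(b+C)I$. Also $D\mathbf G$ has norm at most $1/\lambda$ in $\ell^1$ and in $\ell^2$, and
\[
\|D^2\mathbf G[w,w]\|_1=\big\|D\mathbf G\,D^2\bF[D\mathbf Gw,D\mathbf Gw]\big\|_1\le C\|w\|_2^2 .
\]
The chain rule now gives
\[
\bP p\in\mc V\Big(\frac{a+C}\lambda,\ \frac{b+C}{\lambda^2}+C(a+C)\Big).
\]
The map $x\mapsto\delta_x$ is $C^2$ from $\T$ to $\mc H$. Hence
\[
\|D\m[w]\|_{\mc H}\le C\|w\|_1/N\le C\|w\|_2/\sqrt N,\qquad\|D^2\m[w,w]\|_{\mc H}\le C\|w\|_2^2/N .
\]
As $N\sigma^2\ge1$, we get $\ell_{\rho,\sigma}\in\mc V(C,C)$, so multiplying by this weight adds a constant to each parameter. Choose first $a$ and then $b$ large. Finally $p_N=\lim_n\bP^n1$ in $C^2$, so $p_N\in\mc V$.
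\end{proof}

The next lemma expresses that densities in $\mc V$ tolerate a collective displacement of size $N^{-1/2}$.

\begin{lemma}\label{Lem:Mean}
Let $E$ be a Euclidean space of dimension $d$, and let $e\mapsto v_e\in C^1(\T)$ be linear with $\|v_e\|_{C^1}\le K_0\|e\|$. Put $\phi_e(x)_i=x_i+N^{-1/2}v_e(x_i)$. If $N\ge4K_0^2$, then for every $p\in\mc V$ and every closed $S\subset\T^N$,
\[
\int_Sp\le C\,\sup_{y\in\T^N}\vol\{e\in E:\|e\|\le1,\ y\in\phi_eS\}\int_{\T^N}p ,
\]
where $C$ depends only on $b$, $d$ and $K_0$.
\end{lemma}
\begin{proof}
For $\|e\|\le1$ the map $\phi_e$ is a diffeomorphism that moves points by at most $K_0$ in $\ell^2$. Let $p_e=(p\circ\phi_e)\det D\phi_e$. In the product $p_ep_{-e}$ the first order terms cancel, and the Hessian bound gives
\[
p_e(x)p_{-e}(x)\ge e^{-bK_0^2}p(x)^2\prod_i\Big(1-\frac{v_e'(x_i)^2}N\Big)\ge p(x)^2/C .
\]
Thus $p\le C(p_e+p_{-e})$ pointwise. Integrating over $x\in S$ and $\|e\|\le1$, we obtain
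\[
\int_Sp\le C\int_{\|e\|\le1}\int_{\phi_eS}p(y)\,dy\,de .
\]
The claim follows from Fubini's theorem.
\end{proof}

We now follow such a displacement in time. For $\rho\in\mc M$ define the linearisation $\mc D_\rho$ of $\mc L$ by
\[
\langle\mc D_\rho u,\varphi\rangle=\langle u,\varphi\circ F_\rho\rangle+\int(\varphi\circ f)'(x+A_\rho(x))\,A_u(x)\,d\rho(x),
\]
and put $\mc D_\rho^n=\mc D_{\mc L^{n-1}\rho}\cdots\mc D_\rho$.

\begin{lemma}\label{Lem:Linear}
There is $B>1$ such that for all $\mu,\rho\in\mc M$ and $n\ge1$,
\[
|\mc D_\rho^nu|_4\le B^n|u|_4,\qquad|\mc L^n\mu-\mc L^n\rho-\mc D_\rho^n(\mu-\rho)|_4\le B^n|\mu-\rho|_3^2 .
\]
\end{lemma}
\begin{proof}
The first bound follows from $\|A_u\|_{C^4}\le C|u|_4$. For $u=\mu-\rho$ we have
\[
\langle\mc L\mu-\mc L\rho,\varphi\rangle=\langle u,\varphi\circ F_\mu\rangle+\langle\rho,\varphi\circ F_\mu-\varphi\circ F_\rho\rangle ,
\]
so $|\mc L\mu-\mc L\rho|_3\le C|u|_3$. Let $\|\varphi\|_{C^4}\le1$. In the first term use $\|\varphi\circ F_\mu-\varphi\circ F_\rho\|_{C^3}\le C|u|_3$, and in the second use Taylor's formula. This gives $|\mc L\mu-\mc L\rho-\mc D_\rho u|_4\le C|u|_3^2$. So the norm $r_n$ of the remainder at time $n$ satisfies $r_{n+1}\le Cr_n+C^{2n+1}|u|_3^2$.
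\end{proof}

\begin{lemma}\label{Lem:Unstable}
Let $\Lambda$ be hyperbolic, $z\in\Lambda$, and $e=(e_0,e_1,\dots)\in E^u(z)$. Then $e_0$ is a smooth function of zero mean, and
\[
\|e_0\|_{C^3}\le C\|e\|,\qquad(DT^ne)_0=\mc D^n_{z_0}e_0,\qquad\|e\|\le C|e_0|_4 .
\]
\end{lemma}
\begin{proof}
Since $e$ is in the range of $DT(T^{-1}z)$, we have $e_0=DR(T^{-1}z)(e_1,e_2,\dots)$. The first claims follow from Proposition \ref{Prop:Smooth}. Differentiating $R(z)=P_{z_0}R(z_1,z_2,\dots)$ gives $DR(z)e=\mc D_{z_0}e_0$, and the identity follows by induction. If $e_0=0$, then $DT^ne=(0,\dots,0,e_0,e_1,\dots)$ has norm $\beta^n\|e\|$, which forces $e=0$. The last bound follows because the unit sphere bundle of $E^u$ is compact.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Volume}]
Take $B$ from Lemma \ref{Lem:Linear}. Put $\sigma=N^{-1/2+\epsilon}$ and $\tau=N^{-1/2+2\epsilon}$, so that $B^L\tau\le1$. For $z\in\Lambda$ let
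\[
S(z)=\big\{x:\ \|\m(x)-z_0\|_{\mc H}\le\tau,\ \ \|\m(\bF^Lx)-\mc L^Lz_0\|_{\mc H}\le\tau\big\}.
\]

\textbf{Step 1: One block.} We claim that
\begin{equation}\label{Eq:Block}
\int_{S(z)}p\le\frac{CN^{2\epsilon d}}{J_L(z)}\int p\qquad\text{for all }p\in\mc V .
\end{equation}
Apply Lemma \ref{Lem:Mean} with $E=E^u(z)$ and
\[
v_e(x)=-\frac1{z_0(x)}\int_0^xe_0 .
\]
This function is periodic and $\|v_e\|_{C^3}\le C\|e\|$, since $z_0=R(T^{-1}z)$ is smooth and bounded below. It is chosen so that $\int\varphi'v_ez_0=\int\varphi e_0$. For $x\in S(z)$, $\|e\|\le1$ and $\|\varphi\|_{C^4}\le1$, Taylor's formula gives
\[
\langle\m(\phi_ex)-\m(x),\varphi\rangle=N^{-1/2}\langle\m(x),\varphi'v_e\rangle+O(N^{-1})=N^{-1/2}\langle e_0,\varphi\rangle+O(\tau^2).
\]
Suppose that $y=\phi_ex=\phi_{\tilde e}\tilde x$ with $x,\tilde x\in S(z)$ and $\|e\|,\|\tilde e\|\le1$. Then
\[
\big|\m(\tilde x)-\m(x)-N^{-1/2}(e_0-\tilde e_0)\big|_4\le C\tau^2 .
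\]
Since $\m(\bF^Lx)=\mc L^L\m(x)$, Lemma \ref{Lem:Linear} gives
\[
|\mc D_{z_0}^L(\m(x)-z_0)|_4\le C\tau+CB^L\tau^2\le C\tau ,
\]
and the same holds for $\tilde x$. Combining these estimates, $N^{-1/2}|\mc D_{z_0}^L(e_0-\tilde e_0)|_4\le C\tau$. By Lemma \ref{Lem:Unstable}, $\|DT^L(e-\tilde e)\|\le CN^{2\epsilon}$. So $DT^L$ maps $\{e:\|e\|\le1,\ y\in\phi_eS(z)\}$ to a set of diameter at most $CN^{2\epsilon}$ in $E^u(T^Lz)$. The former set has volume at most $CN^{2\epsilon d}/J_L(z)$, which proves \eqref{Eq:Block}.

\textbf{Step 2: Several blocks.} Let $\ell_j$ be the weight $\ell_{\rho,\sigma}$ with $\rho=\mc L^{jL}z_0$. Define
\[
p^{(0)}=\ell_0p_N,\qquad p^{(j+1)}=\ell_{j+1}\bP^Lp^{(j)},\qquad I_j=\int p^{(j)}=\int\prod_{i=0}^j\ell_i\circ\bF^{iL}\,d\mu_N .
\]
The measure in the statement is at most $e^{q+1}I_q$. By Lemma \ref{Lem:Cone}, $p^{(j)}\in\mc V$, and by induction $p^{(j)}\le\ell_jp_N$. Outside $S(T^{jL}z)$, one of $\ell_j$ and $\ell_{j+1}\circ\bF^L$ is at most $e^{-\tau^2/\sigma^2}=e^{-N^{2\epsilon}}$. Hence \eqref{Eq:Block} gives
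\[
I_{j+1}=\int p^{(j)}\,\ell_{j+1}\circ\bF^L\le\frac{CN^{2\epsilon d}}{J_L(T^{jL}z)}\,I_j+e^{-N^{2\epsilon}} .
\]
Iterate this $q$ times, starting from $I_0\le1$. Since $N^{-C}\le J_L\le N^C$, the terms containing $e^{-N^{2\epsilon}}$ are negligible for large $N$.
\end{proof}

\section{Entropy Formula in the Thermodynamic Limit}\label{Sec:Entropy}
In this section $N\to\infty$ along a subsequence for which $\nu_N\to\nu$.

\begin{proof}[Proof of Proposition \ref{Prop:Entropy}]
We may assume $d=\dim E^u\ge1$. Fix $\epsilon$ and $q$ as in Proposition \ref{Prop:Volume}, and $\delta,\delta',\theta$ as in (H1). Put
\[
n=qL,\qquad n_0=\lceil\log N/|\log\theta|\rceil,\qquad n'=n+2n_0 .
\]

\textbf{Step 1: Localisation near $\Lambda$.} The sets $\Lambda$ and $\mc R\setminus\Lambda$ are compact, disjoint and invariant. Let $U$ and $U'$ be their open $\delta'$-neighbourhoods in $\mc K$. We decrease $\delta'$ so that these have disjoint closures and no $\delta'$-pseudo-orbit steps from one to the other. Let $\mc G$ be the event that $Z(k)\in U\cup U'$ and $\zeta(k)\le N^{-1/2+\epsilon/2}$ for all $0\le k\le n'$. Since $n'=O(\log N)$, Lemma \ref{Lem:Excursion} and Proposition \ref{Prop:Noise} (with $\epsilon/2$) give $\PP(\mc G)\to1$.

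For large $N$ the event $\Omega=\mc G\cap\{Z(k)\in U\}$ does not depend on $k\in[0,n']$, and $\PP(\Omega)\to\nu(\Lambda)>0$. Let $\PP'=\PP(\cdot\,|\Omega)$, with expectation $\E'$. By stationarity, for every fixed $l$,
\begin{equation}\label{Eq:Local}
\text{the $\PP'$-law of }(Z(k),\dots,Z(k+l-1))\text{ tends to the $\nu_\Lambda$-law of }(z,\dots,T^{l-1}z),
\end{equation}
uniformly in $0\le k\le n'$.

\textbf{Step 2: The probability of a macroscopic itinerary.} Let $\mc Q$ be a finite partition of $\mc K$ into sets of diameter less than $\delta/2$ with $\nu$-null boundaries. Let $W$ be the itinerary of $Z(0),\dots,Z(n')$ with respect to $\mc Q$. For each value $w$ taken by $W$ on $\Omega$, choose one trajectory in $\Omega$ with this itinerary, and a point $z^w\in\Lambda$ whose orbit shadows it within $\delta/2$. Then every trajectory in $\Omega\cap\{W=w\}$ stays within $\delta$ of the orbit of $z^w$. By \eqref{Eq:Expansive}, for large $N$ it satisfies
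\begin{equation}\label{Eq:Tube}
\|Z(k)-T^kz^w\|\le N^{-1/2+\epsilon}\qquad\text{for }n_0\le k\le n_0+n .
\end{equation}
Since $x(n_0)$ has law $\mu_N$, Proposition \ref{Prop:Volume} gives
\[
\PP'(W=w)\le C_qN^{2\epsilon dq}/J_n(T^{n_0}z^w).
\]

\textbf{Step 3: Entropy.} Denote Shannon entropy by $\mathsf H$. By Step 2,
\[
\mathsf H_{\PP'}(W)\ge\E'\log J_n(T^{n_0}z^W)-2\epsilon dq\log N-\log C_q .
\]
Extend $\log J_1$ continuously from $\Lambda$ to $\mc K$. By \eqref{Eq:Tube} and \eqref{Eq:Local}, the first term is $n\int\log J_1\,d\nu_\Lambda+o(n)$. Also $q\log N/n\to4\log B$.

For an upper bound, cut $W$ into words of length $l$ and let $\mc Q^l=\bigvee_{i<l}T^{-i}\mc Q$. Subadditivity and \eqref{Eq:Local} give
\[
\mathsf H_{\PP'}(W)\le\frac{n'}l\,\mathsf H_{\nu_\Lambda}(\mc Q^l)+o(n).
\]
Divide both bounds by $n$ and let $N\to\infty$. Since $\limsup n'/n\le1+C/q$, we obtain
\[
\Big(1+\frac Cq\Big)\frac1l\,\mathsf H_{\nu_\Lambda}(\mc Q^l)\ge\int\log J_1\,d\nu_\Lambda-8\epsilon d\log B .
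\]
Now let $l\to\infty$, $q\to\infty$ and $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Invariance was shown in Section \ref{Sec:Noise}. By Proposition \ref{Prop:Entropy} and (H3), $\nu_\Lambda$ satisfies \eqref{Eq:Pesin}. By (H3) again, every measure on $\Lambda$ satisfying \eqref{Eq:Pesin} is an equilibrium state of the H\"older potential $-\log J_1$. By (H2) there is only one.

It remains to see that $\Lambda$ is an attractor, for which we follow \cite[Chapter 4]{Bo}. This is clear if $\dim E^u=0$. Otherwise let $\Lambda_0$ be the set of $z\in\Lambda$ such that $\Lambda$ contains a neighbourhood of $z$ in its unstable manifold. This set is invariant, and it is non-empty by (H3). It is open in $\Lambda$: by the local product structure, stable holonomy maps such a neighbourhood continuously and injectively into the intersection of $\Lambda$ with any nearby local unstable manifold, and invariance of domain applies. By transitivity $\Lambda_0$ is dense in $\Lambda$, and so are its periodic points. The whole unstable manifold of such a periodic point lies in $\Lambda$. As $\Lambda$ is closed and local unstable manifolds vary continuously, $\Lambda$ contains all of them.

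The last assertion of the theorem follows from (H4) and $\nu(\mc R)=1$.
\end{proof}

\section{Linear Response Formula}\label{Sec:Response}
With Theorem \ref{Thm:Main} and Proposition \ref{Prop:Smooth} at hand, we can use the structural stability method of \cite{KKPW,RuD}.

\begin{proof}[Proof of Theorem \ref{Thm:Response}]
Condition \eqref{Eq:E} is open, and so is the hypothesis on $\mc R$, by (H4). By Theorem \ref{Thm:Main}, $\nu_t$ is the only limit point of $\nu_{N,t}$, so $\nu_{N,t}\to\nu_t$. By uniqueness, $\mu_N$ is invariant under permutations of the coordinates. Hence its $k$-particle marginal differs from $\E\,\m(x(0))^{\otimes k}$ by $O(k^2/N)$ in total variation, and converges weakly to $\int z_0^{\otimes k}d\nu_t$. Since $p_N\in\mc V$, the marginal densities are log-Lipschitz uniformly in $N$, so the convergence is uniform. This proves (i).

Let $T$, $\Lambda$ and $\nu$ be the map, the attractor and its SRB measure at $\hat t$. We look for a map $j:\Lambda\to X$ and linear maps $Y(z):E^u(z)\to E^s(z)$ such that
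\begin{equation}\label{Eq:Conj}
j=T_t\circ j\circ T^{-1},\qquad DT_t(j(z))\operatorname{graph}Y(z)=\operatorname{graph}Y(Tz).
\end{equation}
We write the second condition as the fixed point equation of the graph transform. By Proposition \ref{Prop:Smooth}, both equations are $C^1$ in $(t,j,Y)$ when $j$ and $Y$ carry $C^\alpha$ norms. At $t=\hat t$ they are solved by $(\mathrm{id},0)$. The derivative in $(j,Y)$ there is triangular, and its diagonal entries are the identity minus
\[
V\mapsto(DT\,V)\circ T^{-1}\qquad\text{and}\qquad Y\mapsto\big(DT\,Y\,(DT|_{E^u})^{-1}\big)\circ T^{-1}.
\]
The operators $DT^n|_{E^s}$ and $DT^{-n}|_{E^u}$ decay exponentially. Their H\"older constants for a fixed exponent, and the Lipschitz constants of $T^{\pm n}|_\Lambda$, grow at most exponentially. By interpolation, for small $\alpha$ both diagonal entries are inverted on $C^\alpha$ by geometric series.

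The implicit function theorem gives a $C^1$ curve $(j_t,Y_t)$ of solutions. By uniqueness $j_t$ is the conjugacy of (H4). The graph of $Y_t(z)$ is invariant and expanding, so it is the unstable space of $T_t$ at $j_t(z)$. Thus $\psi_t=\log J_{1,t}\circ j_t$ is a $C^1$ curve in $C^\alpha(\Lambda)$. By (H2), the equilibrium state $\varpi_t$ of $-\psi_t$ is a $C^1$ curve in the dual of $C^\alpha(\Lambda)$, and $\nu_t=(j_t)_*\varpi_t$. Therefore
\[
\int\Psi\,d\nu_t=\int\Psi\circ j_t\,d\varpi_t\qquad\text{and}\qquad\rho(t)=\int R(j_t(z);t)\,d\varpi_t(z)
\]
are $C^1$ in $t$, the latter with values in $C^r(\T)$ by Proposition \ref{Prop:Smooth}.

Finally, write $S_n$ for Birkhoff sums and a dot for $\partial_t$ at $\hat t$. The second derivative of the pressure is the asymptotic covariance, so
\begin{equation}\label{Eq:LR}
\partial_t\int\Psi\,d\nu_t\Big|_{t=\hat t}=\int D\Psi[\dot\jmath]\,d\nu-\lim_{n\to\infty}\frac1n\Cov_\nu(S_n\Psi,S_n\dot\psi).
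\end{equation}
Here, splitting $\dot T\circ T^{-1}=V^s+V^u$ along $E^s\oplus E^u$ and differentiating \eqref{Eq:Conj},
\[
\dot\jmath(z)=\sum_{n\ge0}DT^nV^s(T^{-n}z)-\sum_{n\ge1}DT^{-n}V^u(T^nz).\qedhere
\]
\end{proof}

\section{Macroscopic Chaos and Failure of Linear Response}\label{Sec:Examples}
Both parts of Theorem \ref{Thm:Examples} use a reduction to finitely many dimensions.

\begin{lemma}\label{Lem:Reduce}
Let $\Pi:\mc H\to\R^D$ be continuous and affine, and let $\xi\mapsto\Sigma(\xi)$ be a smooth family of positive smooth probability densities. Suppose that $G=\Pi\circ\Sigma$ has bounded range and hyperbolic chain recurrent set. Then
\[
T_\infty z=(\Sigma(\Pi\chi(z_0)),z_0,z_1,\dots)
\]
has hyperbolic chain recurrent set. On this set $T_\infty$ is conjugate to the inverse limit of $G$ on its chain recurrent set, with the same attractors and unstable dimensions.
\end{lemma}
\begin{proof}
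Near $\mc K$, the map $z\mapsto\Pi z_0$ semiconjugates $T_\infty$ to $G$. Two-sided orbits $(\xi_n)$ of $G$ correspond bijectively to those of $T_\infty$ through $z_k=\Sigma(\xi_{-k-1})$. Chain recurrent points project to chain recurrent points, and periodic orbits lift. Since periodic orbits are dense in the inverse limit, the recurrent sets correspond, and so do their unstable sets.

Let $E^s$ consist of the vectors $e$ for which $v=D\Pi\,e_0$ is stable for $G$. Then
\[
DT_\infty^ne=(D\Sigma\,DG^{n-1}v,\dots,D\Sigma\,v,e_0,e_1,\dots)
\]
decays exponentially. Let $E^u$ consist of the vectors $(D\Sigma(\xi_{-k-1})v_{-k-1})_{k\ge0}$, where $(v_n)$ is an unstable orbit of $DG$. The map $e\mapsto D\Pi\,e_0$ identifies $E^u$ with the unstable space of $G$. So $E^u\oplus E^s$ is a hyperbolic splitting.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Examples} Point (i)]
\textbf{Step 1: Writing $G$ as $\Pi\circ\Sigma$.} By convexity we can extend $G$ to a smooth periodic map of $\R^D$ into the interior of the body. By the finite-dimensional version of (H4), we may replace it by a nearby trigonometric polynomial. Its components are then
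\[
G_j(\xi)=\sum_{l\in I_j}\operatorname{Re}\big(c_le^{2\pi ik_l\cdot\xi}\big),\qquad c_l\in\mathbb C,\quad k_l\in\R^D,
\]
with disjoint finite index sets $I_1,\dots,I_D$. Choose smooth functions $b_l\ge0$ on $\T$ with integral one and disjoint supports. Choose a smooth $u:\T\to\R^D$ that equals $k_l/j$ on the support of $b_l$ for $l\in I_j$. Put
\[
\varrho(x,s)=1+\frac2M\sum_{j=1}^D\sum_{l\in I_j}b_l(x)\operatorname{Re}\big(c_le^{-2\pi ijs}\big),\qquad g(y)=(M\cos2\pi jy)_{j=1}^D ,
\]
with $M$ so large that $|\varrho-1|\le1/2$. Define
\[
\Pi w=\langle w,g\rangle,\qquad\Sigma(\xi)(y)=\int_\T\varrho(x,y-u(x)\cdot\xi)\,dx .
\]
Orthogonality of the Fourier modes gives $\Pi\circ\Sigma=G$.

\textbf{Step 2: The coupled system.} Let $s\mapsto s+\alpha(x,s)$ be the inverse of $y\mapsto\int_0^y\varrho(x,s)\,ds$. Then $\alpha\in C^\infty(\T^2)$ and $1+\partial_s\alpha\ge2/3$. For a large integer $m$ take $t=1$ and
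\[
f(x)=mx,\qquad h(x,y)=\frac1m\big(\alpha(x,mx)+u(x)\cdot g(y)\big).
\]
We have $1+\partial_1h\ge2/3-C/m$ and $|\partial_2h|\le C/m$, so \eqref{Eq:E} holds. With $\xi=\Pi w$,
\[
F_w(x)=mx+\alpha(x,mx)+u(x)\cdot\xi .
\]
The quantity $|F_w''|/(F_w')^2$ is bounded uniformly in $m$, so the same $\mc U$, $\chi$ and $\beta$ serve for all large $m$.

\textbf{Step 3: The limit $m\to\infty$.} Let $\Theta(x,y,\xi)=\int_0^{y-u(x)\cdot\xi}\varrho(x,s)\,ds$. The preimages $x_0,\dots,x_{m-1}$ of $y$ under $F_w$ solve $mx_k=k+\Theta(x_k,y,\xi)$. By implicit differentiation,
\[
x_k=\frac km+O(m^{-1}),\qquad\partial_yx_k=\frac1m\,\varrho\Big(\frac km,\,y-u\Big(\frac km\Big)\cdot\xi\Big)+O(m^{-2}),
\]
in every $C^r$ norm with respect to $(y,\xi)$ on bounded sets. So $P_w\varphi(y)=\sum_k\varphi(x_k)\partial_yx_k$ is close to a Riemann sum, and for $r\ge1$
\[
\Big\|P_w\varphi(y)-\Sigma(\xi)(y)\int\varphi\Big\|_{C^r(y,\xi)}\le\frac{C_r}m\|\varphi\|_{C^r}.
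\]
Hence in \eqref{Eq:Series} the term $R_0$ converges to $\Sigma(\Pi\chi(z_0))$ in $C^2$. For $k\ge1$, each of the first $k$ factors of $R_k$, differentiated or not, acts on a function of zero mean and contributes a factor $C/m$. Thus $\sum_{k\ge1}R_k=O(1/m)$ in $C^2$, and $T\to T_\infty$ in $C^2$. For large $m$ the conclusion follows from Lemma \ref{Lem:Reduce} and (H4). By (H4) and the continuity of $R$ in $(f,h)$, it also holds for all nearby pairs.
\end{proof}

For point (ii) we realise the logistic family $Q_t(s)=ts(1-s)$ exactly. Call $t$ \emph{superstable} if the critical point $c=1/2$ is periodic, and let $\bar s(t)$ be the mean of its cycle. The following kind of instability was found by Thunberg \cite{Thu}. We include a proof of the version that we need.

\begin{lemma}\label{Lem:Logistic}
For $t_0$ in a subset of $(3.9,4)$ of positive Lebesgue measure, $\bar s(t)$ has at least two limit points as $t\to t_0$ through superstable parameters.
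\end{lemma}
\begin{proof}
For a set of $t_0\in(3.9,4)$ of positive measure, $Q=Q_{t_0}$ is topologically mixing on $I=[Q^2(c),Q(c)]$ \cite{Jak,Yo}. It is then conjugate on $I$ to a tent map of slope greater than $\sqrt2$. So every subinterval eventually covers $I$, and itineraries separate points. Also $c$ is not periodic.

Let $O$ be either the fixed point $1-1/t_0$ or the $2$-cycle, whose mean is $(1+1/t_0)/2$. These means differ, so it suffices to show that the mean of $O$ is a limit point. As $O$ is repelling, there is a backward orbit $(c_{-n})$ of $c$ in $I$ that converges to $O$. It satisfies $\sup_nc_{-n}<Q(c)$.

Take $t_1<t_0$. By monotonicity of the kneading sequence \cite{MS} and density of hyperbolicity \cite{GS,Ly}, the kneading sequence at $t_1$ is strictly smaller than the one at $t_0$. Hence there is an interval $I'=(y,Q(c))$, with $y>\sup_nc_{-n}$, all of whose points have itineraries between these two sequences. Choose $k$ with $Q^kI'=I$, and $w_n\in I'$ with $Q^kw_n=c_{-n}$. The orbit of $w_n$ reaches $c$ at time $k+n$. Its largest point up to that time lies in $I'$, and so it occurs before time $k$. The itinerary of this point is finite and shift-maximal. By the intermediate value theorem for kneading sequences \cite[\S III.1]{CE}, it is the kneading sequence of a superstable $t\in(t_1,t_0)$.

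Apart from a number of symbols independent of $n$, this sequence repeats the itinerary of $O$. By compactness, for $t$ near $t_0$ a point that follows this itinerary for a long time is close to $O$. Letting $n\to\infty$ and then $t_1\to t_0$, we see that $\bar s(t)$ tends to the mean of $O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Examples} Point (ii)]
Fix $\epsilon>0$ so small that the set in Lemma \ref{Lem:Logistic} meets $(3.9,4-16\epsilon)$ in positive measure. Choose a smooth $\Gamma:\T\to[\epsilon/3,1/16]$ with
\[
\Gamma(\xi)=\xi(1-4\xi)\ \text{ on }[\epsilon,\tfrac14-\epsilon],\qquad\Gamma(\xi)+\Gamma(\xi+\tfrac12)=\tfrac1{16}+\tfrac\epsilon3 .
\]
For $t\in[3,4-16\epsilon]$ the map $t\Gamma$ sends $\R$ into $[\epsilon,\frac14-\epsilon]$. On that interval it equals $Q_t$ in the coordinate $s=4\xi$.

Define $\varrho$ by $\hat\varrho(0)=1$ and $\hat\varrho(k)=c_0|\hat\Gamma(k)|^{1/2}$ for $k\ne0$, with $c_0>0$ so small that $\varrho>0$. Define $g$ by $\hat g=\hat\Gamma/\hat\varrho$, reading $0/0$ as $0$. Both functions are real and smooth, $\varrho-1$ has only odd Fourier modes, and
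\[
\Gamma(\xi)=\int g(y)\varrho(y-\xi)\,dy .
\]
Let $\psi$ be the inverse of $y\mapsto\int_0^y\varrho$, so that $\psi_*1=\varrho$. For a large even $m$ put $E(x)=mx$ and $\psi_m(x)=\psi(mx)/m$. Then $\psi_m$ is a circle diffeomorphism, its derivative is bounded above and below uniformly in $m$, and $E\circ\psi_m=\psi\circ E$. Let
\[
f=\psi_m\circ E,\qquad\varphi=g\circ\psi_m^{-1},\qquad h(x,y)=\varphi(y)/m .
\]
Since $\omega\ge m/C$ and $|\partial_2h|\le C/m$, condition \eqref{Eq:E} holds for $t\in[0,4]$.

Put $\Pi w=t\langle w,\varphi\rangle$ and $\Sigma(\xi)=(\psi_m)_*\varrho(\cdot-\xi)$, so that $\Pi\circ\Sigma=t\Gamma$ and $F_w(x)=\psi_m(mx+\Pi w)$. Let $\mc C$ be the set of densities $\rho$ with $E_*\rho=\varrho$. If $E_*\tilde\rho=1$, then $(\psi_m)_*\tilde\rho\in\mc C$. In particular $P_w1\in\mc C$, and $\Sigma(\xi)\in\mc C$ because $m$ is even. Moreover $P_w\rho=\Sigma(\Pi w)$ for every $\rho\in\mc C$. Therefore $R(z)=\Sigma(\Pi\chi(z_0))$. That is, $T$ is exactly the map $T_\infty$ of Lemma \ref{Lem:Reduce}, with $G=t\Gamma$.

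Let $t\in[3,4-16\epsilon]$ be superstable. The points outside the basin of the critical cycle form an expanding, nowhere dense set \cite{MS}. So $G$ has hyperbolic chain recurrent set, and this cycle is its only attractor. Lemma \ref{Lem:Reduce} and Theorem \ref{Thm:Response} give
\[
\lim_{N\to\infty}\int\varphi(x_1)\,d\mu_{N,t}=\frac{\bar s(t)}{4t}.
\]
The claim now follows from Lemma \ref{Lem:Logistic}.
\end{proof}

\appendix
\section{Appendix}\label{App}
We collect the bounds on $\bF$ used above. Let $\bJ=\log|\det D\bF|$, and let $\|\cdot\|_p$ be the $\ell^p$ norm on $\R^N$.

\begin{lemma}\label{Lem:App}
Under \eqref{Eq:E}, uniformly in $N$ and $x$:
\begin{itemize}
\item[(a)] $\|D\bF\,w\|_p\ge\lambda\|w\|_p$ for $p=1,2,\infty$;
\item[(b)] $\big|\bJ(x)-\sum_i\log|F'_{\m(x)}(x_i)|\big|\le C$;
\item[(c)] $\|D^2\bF[w,w]\|_1\le C\|w\|_2^2$, \ $|D\bJ[w]|\le C\|w\|_1$ \ and \ $|D^2\bJ[w,w]|\le C\|w\|_2^2$.
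\end{itemize}
\end{lemma}
\begin{proof}
We have
\[
D\bF=\diag\big(F'_{\m(x)}(x_i)\big)(I+M),\qquad M_{ij}=\frac1N\,\frac{t\,\partial_2h(x_i,x_j)}{1+A'_{\m(x)}(x_i)} .
\]
Let $\vartheta=\max|t\partial_2h|/(1+\min(t\partial_1h))<1$. Then $|M_{ij}|\le\vartheta/N$, so $M$ has norm at most $\vartheta$ in each $\ell^p$. Since $|F'_{\m(x)}|\ge\lambda/(1-\vartheta)$, this gives (a). The entries of $M^k$ are at most $\vartheta^k/N$ in absolute value. Hence $|\log\det(I+M)|\le\sum_k\vartheta^k/k$, which is (b). For the same reason the entries of $(I+M)^{-1}-I$ are $O(1/N)$.

For (c), let dots denote derivatives in the direction $w$. Put $w_i^*=|w_i|+\|w\|_1/N$ and $w_i^{**}=w_i^2+\|w\|_2^2/N$, and note that $(w_i^*)^2\le2w_i^{**}$. A smooth function of $x_i$ and of averages $\frac1N\sum_j\gamma(x_i,x_j)$, with $\gamma$ smooth, has first derivative $O(w_i^*)$ and second derivative $O(w_i^{**})$. This applies to $\bF_i$ and to $\log|F'_{\m(x)}(x_i)|$, and summing over $i$ gives the required bounds for these terms. In the same way
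\[
\dot M_{ij}=O\big((w_i^*+w_j^*)/N\big),\qquad\ddot M_{ij}=O\big((w_i^{**}+w_j^{**})/N\big),
\]
and these entrywise bounds are preserved under multiplication by $(I+M)^{-1}$. The first two derivatives of $\log\det(I+M)$ are
\[
\tr\big((I+M)^{-1}\dot M\big)\qquad\text{and}\qquad\tr\big((I+M)^{-1}\ddot M\big)-\tr\big(((I+M)^{-1}\dot M)^2\big).
\]
They are therefore $O(\|w\|_1/N)$ and $O(\|w\|_2^2/N)$ respectively.
\end{proof}

\end{document}
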